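\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem{construction}[thm]{Construction}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\wh}{\widehat}

\title{$\CAT(-1)$ cusped spaces\\ for Coxeter groups and groups with walls}
\author{Claude}
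\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every relatively hyperbolic pair $(W,\cP)$ with $W$ a Coxeter group acts geometrically finitely on a proper $\CAT(-1)$ space that is equivariantly quasi-isometric to its cusped Cayley graph. This answers a question of Field, Gupta, Lyman and Stark. The peripheral subgroups need not be abelian or parabolic. The same conclusion holds for every relatively hyperbolic group with an undistorted action on a space with walls whose wall stabilizers are relatively quasiconvex. Our space is assembled from compact hyperbolic polytopes and from convex subsets of infinite-dimensional real hyperbolic space. The link condition is verified using a perturbative form of Gromov's flag criterion that allows both squares and acute angles.
\end{abstract}

\section{Introduction}

Relative hyperbolicity is a coarse abstraction of geometrically finite actions in negative curvature. A relatively hyperbolic pair $(G,\cP)$ acts on its cusped Cayley graph, which is $\delta$-hyperbolic, but the classical examples act on $\CAT(-1)$ spaces and so carry much finer structure. For instance, their boundaries have a canonical visual metric and an invariant cross-ratio. Whether the coarse notion can be upgraded to the fine one is a problem that goes back to Gromov \cite[Section 7.B]{Gro93}.

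For hyperbolic Coxeter groups the upgrade is a theorem of Moussong \cite{Mou}. Caprace \cite{Cap} determined when a Coxeter group is hyperbolic relative to parabolic subgroups, but there has been no general relative version of Moussong's metric. Field, Gupta, Lyman and Stark \cite[Theorem C]{FGLS} constructed one when the defining graph is complete with labels at least three, so that the peripheral subgroups are Euclidean triangle groups. They used it to bound the conformal dimension of the Bowditch boundary. They asked whether every relatively hyperbolic pair has such a model, and in particular whether every Coxeter group does.

Some hypothesis is needed, since a recent preprint \cite{OAI} constructs a hyperbolic group with no geometric action on a proper $\CAT(0)$ space. We show that for Coxeter groups the answer is positive.

\begin{thmAlph}\label{thmA}
Let $W$ be a finitely generated Coxeter group and let $(W,\cP)$ be any relatively hyperbolic pair. Then $(W,\cP)$ admits a geometrically finite action on a proper $\CAT(-1)$ space that is equivariantly quasi-isometric to the cusped Cayley graph.
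\end{thmAlph}

The proof uses only the walls of $W$, and it gives the following more general statement. The terminology is recalled in Section~\ref{sec:prelim}.

\begin{thmAlph}\label{thmB} (Theorem~\ref{thm:main}.)
Let $(G,\cP)$ be a relatively hyperbolic pair. Suppose that $G$ acts on a space with walls, such as a $\CAT(0)$ cube complex, so that an orbit map is a quasi-isometric embedding for the wall metric and the wall stabilizers are relatively quasiconvex. Then $(G,\cP)$ admits a geometrically finite action on a proper $\CAT(-1)$ space $Y$ that is equivariantly quasi-isometric to the cusped Cayley graph.

The space $Y$ is the union of a $G$-cocompact complex of compact hyperbolic polytopes and one cusp for each peripheral coset. Each cusp is a closed convex subset of real hyperbolic space of at most countable dimension.
\end{thmAlph}

The peripheral subgroups may have exponential growth, as a product of free groups does, in which case no Hadamard manifold of pinched negative curvature can serve as a model. The action on the cube complex need not be cocompact. This matters for Theorem~\ref{thmA}, because the Niblo--Reeves complex \cite{NR} is not cocompact when $W$ contains a Euclidean triangle group; see \cite{CM}. The collection $\cP$ may also be empty.

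Here is the idea of the proof. A $\CAT(0)$ cube complex can be made $\CAT(-1)$ by using small regular hyperbolic cubes, provided that its links contain no squares, that is, no induced $4$-cycles \cite{Gro87}. We do not try to remove the squares. We first thicken the cube complex by declaring two walls to cross whenever they come close in the cusped Cayley graph. All the walls that meet a horoball then span a single cube, usually of infinite dimension, and this cube will contain the cusp. We then shear the cubes, so that directions pointing into well separated halfspaces make a slightly obtuse angle. Shearing also creates acute angles, so Moussong's lemma does not apply. However, the thickening ensures that no acute angle lies on a square, and hyperbolicity ensures that every square contains an obtuse angle. This turns out to be enough.

\begin{thmAlph}\label{thmC} (Theorem~\ref{thm:link}.)
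Let $L$ be a finite flag complex and let $a$ be a real function on its edges. Suppose that on each square of $L$ the function $a$ is nonnegative and not identically zero. If each edge $e$ is given length $\frac\pi2+\eta\, a(e)+O(\eta^2)$, then the resulting piecewise spherical complex is $\CAT(1)$ for all sufficiently small $\eta>0$.
\end{thmAlph}

Several ingredients have precedents. The thickened complex is an instance of the Sageev--Roller construction \cite{Sag,Rol}. Its division into a cocompact part and peripheral parts parallels the relative cocompactness theorem of Hruska--Wise \cite{HW}. The proof of Theorem~\ref{thmC} refines Gromov's proof of the flag criterion, and the passage from Euclidean to nearby hyperbolic cells follows Gromov and Moussong. Brady--Crisp \cite{BC} showed that one may have to raise the dimension to pass from $\CAT(0)$ to $\CAT(-1)$, and Brown \cite{Bro} constructed $\CAT(-1)$ metrics for hyperbolic limit groups. Coarse hyperbolic models for general Coxeter groups are constructed by Cashen--Chu--Tao \cite{CCT}.

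\paragraph{Additional applications.}
The hypotheses of Theorem~\ref{thmB} can often be checked without knowing $\cP$.

\begin{corollary}\label{cor:cube}
If a finite-index subgroup of $G$ acts geometrically on a $\CAT(0)$ cube complex, then the conclusion of Theorem~\ref{thmB} holds for every relatively hyperbolic pair $(G,\cP)$.
\end{corollary}

For a nonelementary pair as in Theorem~\ref{thmB}, Bourdon's theorem \cite{Bou} gives a visual metric of parameter $e$ on the Bowditch boundary, whose cross-ratios are $G$-invariant. By Paulin's theorem \cite{Pau}, its Hausdorff dimension is the critical exponent of the action on $Y$, which may be infinite. Thus the reduction used in \cite{FGLS}, from upper bounds on conformal dimension to orbit counting, is available for all relatively hyperbolic Coxeter groups.

\paragraph{Further directions.}
We do not address the quasi-isometric classification conjectured in \cite{FGLS}. Our construction also leaves the following questions open.

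\begin{question}
Can the space in Theorem~\ref{thmA} be chosen finite-dimensional, with $W$ acting as a reflection group?
\end{question}

\begin{question}
Does the conclusion of Theorem~\ref{thmB} hold whenever $G$ is a $\CAT(0)$ group?
\end{question}

\paragraph{Outline.}
Section~\ref{sec:prelim} extends halfspaces to quasiconvex subsets of the cusped Cayley graph. Section~\ref{sec:link} proves Theorem~\ref{thmC} and can be read independently. We build the thickened cube complex in Section~\ref{sec:cube}. In Section~\ref{sec:model} we metrize it, attach the cusps, and prove the remaining results.

\section{Preliminaries}\label{sec:prelim}

\subsection{The cusped Cayley graph}

Throughout, $G$ is finitely generated and $\cP$ is a finite collection of infinite, finitely generated subgroups. Fix a finite generating set $S$ of $G$ that contains a generating set of each $P\in\cP$. Let $d_S$ be the word metric, and let $d_P$ be the intrinsic word metric on a left coset of $P$.

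The \emph{horoball} $B$ over a coset $B_0$ of $P$ is the graph with vertex set $B_0\times\mathbb Z_{\ge0}$ in which $(p,n)$ is joined to $(p,n+1)$, and to $(p',n)$ whenever $0<d_P(p,p')\le2^n$. We call $n$ the \emph{depth}. The \emph{cusped Cayley graph} $(X,d)$ is obtained by attaching all of these horoballs to the Cayley graph at depth zero \cite{GM}. It is locally finite. We assume that $(G,\cP)$ is \emph{relatively hyperbolic}, meaning that geodesic triangles in $X$ are $\delta$-slim for some $\delta$.

Let $\pi\colon X^{(0)}\to G$ be the projection $(p,n)\mapsto p$. The vertical rays of a horoball $B$ converge to a single point $\xi_B\in\partial X$, and distinct horoballs give distinct points.

As in \cite{FGLS}, a proper action of $G$ on a proper hyperbolic space is \emph{geometrically finite} if every limit point is conical or bounded parabolic. The action on $X$ has this property, with maximal parabolic subgroups the conjugates of the members of $\cP$ \cite{Bow,GM}. Hence so does any proper action on a proper hyperbolic space that is equivariantly quasi-isometric to $X$.

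\begin{defn}
A set $A\subset G$ is \emph{relatively $r$-quasiconvex} if every element of $G$ on a geodesic of $X$ with endpoints in $A$ lies within $d_S$-distance $r$ of $A$. The \emph{$r$-shadow} of $A$ is
\[\Sh_r(A)=\{z\in X^{(0)} : d_S(\pi z,A)\le r\}.\]
\end{defn}

A subgroup is \emph{relatively quasiconvex} if it has this property for some $r$; this is condition (QC-3) of \cite{Hru}. We use three known facts.
\begin{enumerate}
\item[(F1)] Every geodesic in a horoball is within Hausdorff distance $4$ of a geodesic with the same endpoints that consists of at most two vertical segments and one horizontal segment of length at most $3$ \cite[Lemma 3.10]{GM}.
\item[(F2)] Every $P\in\cP$ is undistorted in $G$ \cite[Lemma 5.4]{Osi}.
\item[(F3)] Every finitely generated undistorted subgroup of $G$ is relatively quasiconvex \cite[Theorem 1.5]{Hru}.
\end{enumerate}

\begin{lemma}\label{lem:shadow}
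If $A$ is relatively $r$-quasiconvex, then $\Sh_r(A)$ is quasiconvex in $X$, with a constant depending only on $r$ and $\delta$.
\end{lemma}
\begin{proof}
Let $z,z'\in\Sh_r(A)$, and choose $g,g'\in A$ within $d_S$-distance $r$ of $\pi z$ and $\pi z'$. The vertical segments $[z,\pi z]$ and $[z',\pi z']$ have their vertices in $\Sh_r(A)$. The elements of $G$ on a geodesic $[g,g']$ also lie in $\Sh_r(A)$, and so do the vertical rays above them. Between two consecutive such elements, $[g,g']$ is an edge or a geodesic in a horoball. By (F1), it therefore stays uniformly close to $\Sh_r(A)$. Now use the slimness of the geodesic hexagon with vertices $z,\pi z,g,g',\pi z',z'$.
\end{proof}

\subsection{Walls}

\begin{defn}
A \emph{wall structure} on $G$ is a $G$-set $\cH$ of \emph{halfspaces} with an equivariant involution $h\mapsto h^*$. Each halfspace determines, equivariantly, a nonempty subset of $G$, which we also denote by $h$, and $h^*$ determines its complement. Different halfspaces may determine the same subset. A \emph{wall} is a pair $\{h,h^*\}$. We require the number $\#(g,g')$ of walls separating any two elements $g,g'\in G$ to be finite.

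The structure is \emph{undistorted} if $d_S\le K\#+K$ for some $K$. It is \emph{relatively quasiconvex} if every wall stabilizer is relatively quasiconvex.
\end{defn}

Invariance gives the reverse inequality $\#\le K'd_S$ for some $K'$. An action as in Theorem~\ref{thmB} yields an undistorted, relatively quasiconvex wall structure: pull the halfspaces back by the orbit map, and discard the walls that do not separate the orbit. We fix such a structure from now on.

\begin{lemma}\label{lem:halfspace}
There is $r$ such that every halfspace is relatively $r$-quasiconvex.
\end{lemma}
\begin{proof}
Let $\partial h$ be the set of endpoints of the Cayley graph edges that join $h$ to $h^*$. There are finitely many orbits of pairs consisting of a wall and an edge that it cuts. So there are finitely many orbits of walls, and it suffices to treat a single halfspace $h$. For the same reason, the stabilizer $H$ of its wall has finitely many orbits in $\partial h$, so $H$ and $\partial h$ are at finite Hausdorff distance. For large $r'$, the set $E=\Sh_{r'}(H)$ contains $\pi^{-1}(\partial h)$ and is quasiconvex by Lemma~\ref{lem:shadow}.

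Let $c$ be a geodesic with endpoints in $h$, and let $p\in h^*$ lie on $c$. On each side of $p$, the geodesic $c$ contains two consecutive elements $u,w$ of $G$ that are separated by the wall. If $c$ joins them by an edge, then $u\in E$. Otherwise $c$ joins them through a horoball. By (F1), it then passes within distance $4$ of a vertex $(u,n)$ with $d_P(u,w)\le3\cdot2^n$. A shortest path from $u$ to $w$ in the coset contains some $e\in\partial h$, and $d((u,n),(e,n))\le3$.

Thus $c$ comes within distance $7$ of $E$ on both sides of $p$. So $d(p,E)$ is bounded independently of $c$ and $p$. Since $X$ is locally finite, $d_S(p,\pi E)$ is bounded, and hence so is $d_S(p,h)$.
\end{proof}

\begin{notation}
Fix $r$ as in Lemma~\ref{lem:halfspace}, and put $\wh h=\Sh_r(h)$. For a horoball $B$, let $\cH_B$ be the set of halfspaces $h$ such that $\wh h$ meets $B$.
\end{notation}

\begin{lemma}\label{lem:hat}
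The sets $\wh h$ have the following properties.
\begin{enumerate}
\item $\wh h\cup\wh{h^*}=X^{(0)}$. In particular $d(\wh h,\wh{h^*})\le1$, and if $\wh k$ misses $\wh{h^*}$ then $\wh k\subset\wh h$.
\item There is $\kappa$ such that a geodesic lies in the $\kappa$-neighborhood of $\wh h$ whenever each of its endpoints is either in $\wh h$ or is a point $\xi_B$ with $h\in\cH_B$.
\item For each $\rho$ there is $N(\rho)$ such that, for every $g\in G$, at most $N(\rho)$ walls satisfy both $d(g,\wh h)\le\rho$ and $d(g,\wh{h^*})\le\rho$.
\item If $h,k\in\cH_B$, then $d(\wh h,\wh k)\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $X$ is connected and both sets are nonempty. If $h\in\cH_B$, then $\wh h$ contains the vertices of a vertical ray of $B$. Together with Lemma~\ref{lem:shadow} this gives (2). It also gives (4), since any two vertical rays of $B$ eventually come within distance one. In (3), each wall in question separates two points of a word ball about $g$ whose radius depends only on $\rho$.
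\end{proof}

\begin{defn}
Put $R=2\kappa+8\delta+2$. Two halfspaces $h,k$ are \emph{apart} if $d(\wh h,\wh k)>1$, and they are \emph{far} if $d(\wh h,\wh k)>R$.
\end{defn}

\begin{lemma}\label{lem:square}
If $h_1,h_3$ are far and $h_2,h_4$ are far, then $h_i,h_{i+1}$ are apart for some $i\in\mathbb Z/4$.
\end{lemma}
\begin{proof}
Otherwise, choose $p_i\in\wh{h_i}$ within distance one of $\wh{h_{i+1}}$. The side $[p_{i-1},p_i]$ of the resulting quadrilateral lies within $\kappa+2\delta+1$ of $\wh{h_i}$. Each side lies in the $2\delta$-neighborhood of the other three. Since a side is connected, some two opposite sides come within $4\delta$ of each other. The corresponding halfspaces are not far, a contradiction.
\end{proof}

\section{Perturbing all-right flag complexes}\label{sec:link}

Let $L$ be a finite simplicial complex with spherical simplices and vertex set $I$. Write $c_{ij}$ for the cosine of the length of the edge $ij$, and put $c_{ii}=1$. A point of $L$ has coordinates $x_i\ge0$, supported on a simplex, with $\sum c_{ij}x_ix_j=1$.

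The open star $\{x_i>0\}$ is locally isometric to an open subset of the spherical suspension of $\Lk(i)$. Under this identification, $f_i=\sum_jc_{ij}x_j$ is the cosine of the distance to the pole. The Euclidean cone over a suspension splits off a line, with coordinate $f_i$. Therefore, along a unit speed local geodesic,
\begin{equation}\label{eq:ode}
f_i''+f_i=0\qquad\text{on } T_i=\{t: x_i(t)>0\}.
\end{equation}
If all edges have length $\pi/2$, then $f_i=x_i$ and the closed star of $i$ is half of the suspension. In that case the equation holds on every interval that the geodesic spends in the closed star.

\begin{lemma}\label{lem:circle}
Let $L_0$ be a finite flag complex with all edges of length $\pi/2$, and let $x(t)$ be a closed unit speed local geodesic of length $\ell\le2\pi$. Then $\ell=2\pi$, and each coordinate that is not identically zero has the form
\[x_i(t)=\lambda_i\max\{0,\sin(t-\theta_i)\},\qquad\lambda_i>0.\]
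Call such a vertex $i$ \emph{active}. For each active $i$ there is an active vertex $i'$, not adjacent to $i$, with $\theta_{i'}=\theta_i+\pi$ modulo $2\pi$.
\end{lemma}
\begin{proof}
Equation \eqref{eq:ode} has no positive periodic solution. So each component of each $T_i$ is an interval of length $\pi$ on which $x_i$ is a sinusoid. Let $J$ be a component of $T_i$, with right endpoint $t_1$. Just after $t_1$, the support of $x(t)$ is a fixed simplex $\tau$.

Suppose that every vertex of $\tau$ is equal or adjacent to $i$. Since $L_0$ is flag, the geodesic then lies in the closed star of $i$ near $t_1$. So $x_i''+x_i=0$ near $t_1$, and $x_i$ becomes negative, which is impossible. Hence $\tau$ has a vertex $i'\ne i$ that is not adjacent to $i$. The set $T_{i'}$ is disjoint from $T_i$ and has a component of length $\pi$ starting at $t_1$. As $\ell\le2\pi$, it follows that $\ell=2\pi$ and that $T_i$ and $T_{i'}$ are opposite open half-circles.
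\end{proof}

\begin{thm}\label{thm:link}
Let $L$ be a finite flag complex, and let real numbers $a_{ij}$ be assigned to its edges. Suppose that on each square of $L$ all four numbers are nonnegative and at least one is positive. For small $\eta>0$, let $L_\eta$ be a piecewise spherical structure on $L$ with $c_{ij}=-\eta a_{ij}+O(\eta^2)$. Then $L_\eta$ is $\CAT(1)$ for all sufficiently small $\eta>0$.
\end{thm}
\begin{proof}
We induct on the dimension, the case of dimension zero being trivial. The link of a vertex $k$ is a full subcomplex of $L$, so it satisfies the hypothesis on squares. Its edges have cosines
\[\frac{c_{ij}-c_{ik}c_{jk}}{\sqrt{(1-c_{ik}^2)(1-c_{jk}^2)}}=-\eta a_{ij}+O(\eta^2).\]
So all vertex links are $\CAT(1)$ for small $\eta$. If the theorem fails, then by \cite[Theorem II.5.4]{BH} there are isometrically embedded circles $x^\eta$ in $L_\eta$, of lengths $\ell_\eta<2\pi$, along a sequence $\eta\to0$.

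\medskip
\noindent{\bf Step 1: the limit circle.}
The lengths $\ell_\eta$ are bounded away from zero. Indeed, on a sufficiently short loop some $x_i$ and the corresponding $f_i$ stay positive, which contradicts \eqref{eq:ode}. Radial projection $L_\eta\to L_0$ is $(1+O(\eta))$-bilipschitz. After passing to a subsequence, the circles therefore converge uniformly to an isometrically embedded circle $x^0$ in $L_0$. Lemma~\ref{lem:circle} applies to $x^0$, and in particular $\ell_\eta\to2\pi$.

View the circles as curves in Euclidean space $\mathbb R^I$. Their speeds tend uniformly to $1$, which is the speed of $x^0$. Weak convergence together with convergence of norms shows that, after linear reparametrization, the derivatives converge in $L^2$.

For Lipschitz functions $u,w$ on a circle, put $\mathcal I(u,w)=\int(u'w'-uw)$. We have shown that $\mathcal I(x^\eta_i,x^\eta_j)\to\mathcal I(x^0_i,x^0_j)$. If $j$ is active, then $(x_j^0)''+x_j^0$ consists of point masses of weight $\lambda_j$ at $\theta_j$ and $\theta_j+\pi$. Hence, for active $i$ and $j$,
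\begin{equation}\label{eq:I}
\mathcal I(x^0_i,x^0_j)=-\lambda_i\lambda_j\,|\sin(\theta_i-\theta_j)|.
\end{equation}

\medskip
\noindent{\bf Step 2: squares.}
For active $i$, define
\[b_i=\sum_j a_{ij}\,\lambda_i\lambda_j\,|\sin(\theta_i-\theta_j)|,\]
where $j$ ranges over the active neighbors of $i$. Suppose that $i,j$ are active and $\sin(\theta_i-\theta_j)\neq0$. Then each of the half-circles $T_i,T_{i'}$ meets each of $T_j,T_{j'}$, so $i,j,i',j'$ is a square. It follows that every $b_i$ is nonnegative. At least one such pair $i,j$ exists, since the coordinates of $x^0$ do not all vanish at time $\theta_i$. The corresponding square has an edge on which $a$ is positive, so some $b_i$ is positive.

\medskip
\noindent{\bf Step 3: the length of $x^\eta$.}
Let $i$ be active. Multiplying \eqref{eq:ode} by $x_i^\eta$ and integrating by parts gives $\mathcal I(x_i^\eta,f_i)=0$. By \eqref{eq:I},
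\[\mathcal I(x_i^\eta,x_i^\eta)=-\sum_{j\text{ adjacent to }i}c_{ij}\,\mathcal I(x^\eta_i,x^\eta_j)=-\eta b_i+o(\eta).\]
Let $\tau_i$ be the measure of the set on which $x^\eta_i>0$. This set is disjoint from the corresponding set for $i'$, so it is a union of intervals of length at most $\tau_i$. Wirtinger's inequality gives
\[\Bigl(\frac{\pi^2}{\tau_i^2}-1\Bigr)\int(x_i^\eta)^2\le-\eta b_i+o(\eta).\]
Since $\int(x_i^\eta)^2\to\pi\lambda_i^2/2$, we obtain $\tau_i\ge\pi+\eta b_i/\lambda_i^2-o(\eta)$. Now choose $i$ with $b_i>0$. As $b_{i'}\ge0$,
\[\ell_\eta\ge\tau_i+\tau_{i'}\ge2\pi+\eta b_i/\lambda_i^2-o(\eta).\]
This exceeds $2\pi$ for small $\eta$, a contradiction.
\end{proof}

\section{A thickened cube complex}\label{sec:cube}

\subsection{The complex $Z$}

\begin{construction}
For $g\in G$, define $\sigma(g)\colon\cH\to\{0,1\}$ by setting $\sigma(g)_h=1$ exactly when $g\in h$. Let $Z$ be the set of functions $x\colon\cH\to[0,1]$ such that
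\begin{enumerate}
\item $x_h+x_{h^*}=1$ for all $h$;
\item $x_h=\sigma(1)_h$ for all but finitely many $h$; and
\item no two halfspaces in $\supp x=\{h:x_h>0\}$ are far.
\end{enumerate}
Then $Z$ is a cube complex with a $G$-action, and each $\sigma(g)$ is a vertex. The smallest cube containing $x$ is $\{x'\in Z:\supp x'\subset\supp x\}$.

An edge at a vertex $v$ replaces some $h^*\in\supp v$ by $h$, and we call it \emph{the edge $h$}. A finite set of edges at $v$ spans a cube exactly when no two of them are far. In particular, $\Lk(v,Z)$ is flag.
\end{construction}

\begin{lemma}\label{lem:sc}
The cell complex $Z$ is connected and simply connected.
\end{lemma}
\begin{proof}
We recall Sageev's argument \cite{Sag}. Let $v\ne\sigma(1)$ be a vertex. In the finite set $\supp\sigma(1)\setminus\supp v$, choose $h$ with $\wh h$ maximal under inclusion. If $h$ were far from some $k\in\supp v$, then $k^*$ would belong to the same finite set, and $\wh h\subsetneq\wh{k^*}$ by Lemma~\ref{lem:hat}(1). So $h$ is an edge at $v$, and it reduces the number of walls on which $v$ differs from $\sigma(1)$. Thus $Z$ is connected.

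On an edge loop, take a vertex at which this number is greatest. The two halfspaces labeling the adjacent edges both contain $1$. So the edges are equal or span a $2$-cube, and the loop can be pushed toward $\sigma(1)$. Repeating this contracts the loop.
\end{proof}

Let $\chi(h,k)$ be $1$ if $h,k$ are apart, and $0$ otherwise. For halfspaces of distinct walls, put
\begin{equation}\label{eq:a}
a(h,k)=\chi(h,k)+\chi(h^*,k^*)-\chi(h,k^*)-\chi(h^*,k).
\end{equation}

\begin{prop}\label{prop:squares}
For each vertex $v$, the function $a$ is nonnegative and not identically zero on each square of $\Lk(v,Z)$.
\end{prop}
\begin{proof}
Let $h_1,h_2,h_3,h_4$ be a square. Opposite halfspaces are far, and consecutive ones are not. If $h_1^*,h_2$ were apart, then $\wh{h_2}\subset\wh{h_1}$, so $h_2$ would be far from $h_3$. If $h_1,h_2^*$ were apart, then $\wh{h_1}\subset\wh{h_2}$, so $h_1$ would be far from $h_4$. Therefore $a(h_1,h_2)\ge\chi(h_1,h_2)\ge0$, and likewise on the other three edges. Lemma~\ref{lem:square} supplies an edge on which $\chi=1$.
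\end{proof}

\subsection{The thick part and the peripheral cubes}

\begin{notation}
For a horoball $B$, an element $g\in G$, and a constant $\rho$ chosen below, define subcomplexes
\[Q_B=\{x\in Z:\supp x\subset\cH_B\},\qquad Z(g)=\{x\in Z: d(g,\wh h)\le\rho\text{ for all }h\in\supp x\}.\]
The \emph{thick part} is $Z_0=\bigcup_gZ(g)$, and we put $A_B=Z_0\cap Q_B$.
\end{notation}

By Lemma~\ref{lem:hat}(4), no two halfspaces of $\cH_B$ are apart. So $Q_B$ is convex as a set of functions, and each of its finite subsets lies in a cube of $Q_B$. Note also that $\sigma(B_0)\subset A_B$.

\begin{prop}\label{prop:structure}
For large $\rho$, the following hold.
\begin{enumerate}
\item Every cube of $Z$ lies in $Z_0$ or in some $Q_B$. If $B\ne B'$, then $Q_B\cap Q_{B'}\subset Z_0$.
\item The complex $Z_0$ is locally finite, and $G$ acts on it properly and cocompactly.
\item If $Z(g)$ meets $Q_B$, then $d_S(g,B_0)$ is uniformly bounded. Consequently the family $\{A_B\}$ is locally finite, and the stabilizer of $B$ acts cocompactly on $A_B$.
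\end{enumerate}
\end{prop}
\begin{proof}
(1) We use the standard coarse Helly argument. In this paragraph, ``close'' means within a distance depending only on $\delta,\kappa,R$. Let $x$ be an interior point of a cube. All but finitely many $h\in\supp x$ contain $1$, so we can choose $h\in\supp x$ maximizing $d(1,\wh h)$. Let $z\in\wh h$ be a point nearest to $1$. Given $k\in\supp x$, choose $u\in\wh h$ and $w,w'\in\wh k$ with $d(u,w)\le R$ and $d(1,w')\le d(1,z)$. By quasiconvexity, $z$ is close to $[1,u]$, and hence to $[1,w]$. So it is close to $[w,w']$ or to $[1,w']$. In the first case it is close to $\wh k$. In the second case it is close to $w'$, because $d(1,w')\le d(1,z)$.

Thus there is a uniform $R_1$ with $d(z,\wh k)\le R_1$ for all $k\in\supp x$. If $z$ has depth greater than $R_1$ in a horoball $B$, then the cube lies in $Q_B$. Otherwise it lies in $Z(\pi z)$, provided that $\rho\ge2R_1$.

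If $B\ne B'$, then a geodesic from $\xi_B$ to $\xi_{B'}$ contains some $g\in G$. By Lemma~\ref{lem:hat}(2), we have $Q_B\cap Q_{B'}\subset Z(g)$, provided that $\rho\ge\kappa$.

(2) By Lemma~\ref{lem:hat}(3), the points of $Z(g)$ agree with $\sigma(g)$ outside a fixed set of at most $N(\rho)$ walls. So $Z(g)$ is a finite complex. If it meets $Z(g')$, then $\#(g,g')\le2N(\rho)$, which leaves finitely many possibilities for $g'$.

(3) Let $x\in Z(g)\cap Q_B$. A geodesic ray from $g$ to $\xi_B$ passes through some $p\in B_0$. Consider the halfspaces $h$ with $g\in h$ and $p\in h^*$. With at most $N(\rho)$ exceptions, they satisfy $x_h=1$ and so lie in $\cH_B$. For those, Lemma~\ref{lem:hat}(2) gives $d(p,\wh h)\le\kappa$. Hence $\#(g,p)\le N(\rho)+N(\kappa)$, which bounds $d_S(g,p)$.
\end{proof}

Fix such a $\rho$. The links in $Z$ may be infinite, and the next construction isolates the finite parts of them that we need.

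\begin{construction}
For a vertex $v$ of $A_B$, let $F_B(v)$ be the smallest cube of $Q_B$ that contains all the cubes of $A_B$ at $v$. For a vertex $v$ of $Z_0$, let $Z_v$ be the union of the cubes of $Z_0$ at $v$ and of the cubes $F_B(v)$ with $v\in A_B$. By Proposition~\ref{prop:structure}, the complexes $Z_v$ are finite and fall into finitely many orbits.
\end{construction}

\begin{lemma}\label{lem:full}
Every cube of $Z_v$ at $v$ that lies in $Q_B$ is a face of $F_B(v)$. Moreover, $\Lk(v,Z_v)$ is a full subcomplex of $\Lk(v,Z)$.
\end{lemma}
\begin{proof}
Such a cube lies in $Z_0$, in $F_B(v)$, or in $F_{B'}(v)$ with $B'\neq B$. In the last case it lies in $Q_B\cap Q_{B'}\subset Z_0$. The first claim now follows from the definition of $F_B(v)$.

Next let $C$ be a cube of $Z$ at $v$ whose edges at $v$ lie in $Z_v$. If $C$ is not in $Z_0$, then it lies in some $Q_B$. Its edges at $v$ then lie in $F_B(v)$, and so $C\subset F_B(v)$. In either case $C\subset Z_v$.
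\end{proof}

\section{The $\CAT(-1)$ model space}\label{sec:model}

We can now prove Theorem~\ref{thmB}, in the following form.

\begin{thm}\label{thm:main}
Let $(G,\cP)$ be a relatively hyperbolic pair with an undistorted, relatively quasiconvex wall structure. The space $Y$ of Construction~\ref{con:Y} is proper and $\CAT(-1)$, and it is equivariantly quasi-isometric to $X$. The action of $G$ on $Y$ is geometrically finite, with maximal parabolic subgroups the conjugates of the members of $\cP$.
\end{thm}

\subsection{Hyperbolic cubes}

\begin{construction}
Let $0<\eta<1$. For $x,x'\in Z$, define
\[\beta(x,x')=\frac12\sum_hx_hx'_{h^*}+\eta\sum_{h,k}\chi(h,k)\,x_hx'_k,\qquad\langle x,x'\rangle=-1-\eta^2\beta(x,x').\]
These sums are finite. Indeed, let $\mathcal E$ be the finite set of halfspaces in $\supp x\cup\supp x'$ that do not contain $1$. A nonzero term involves two disjoint halfspaces, so one of them is in $\mathcal E$. The other is either in $\mathcal E$ or separates $1$ from the first, which leaves finitely many choices.

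The function $\langle\cdot,\cdot\rangle$ is symmetric, $G$-invariant, at most $-1$, and affine in each variable. So it extends to a symmetric bilinear form on the linear span of each cube. Let $e_h$ be the edge vector that equals $1$ at $h$, equals $-1$ at $h^*$, and vanishes elsewhere. For distinct walls of a cube, \eqref{eq:a} gives
\begin{equation}\label{eq:gram}
\langle e_h,e_h\rangle=\eta^2,\qquad\langle e_h,e_k\rangle=-\eta^3a(h,k).
\end{equation}

Let $C$ be a cube of some $Z_v$ or of some $Q_B$. The matrix \eqref{eq:gram} is positive definite if $\eta$ is small, uniformly in $C$. In the first case this is because $\dim C$ is bounded, and in the second it is because $a$ vanishes. The form on the span of $C$ is therefore Lorentzian. Radial projection to the hyperboloid identifies $C$ with a compact convex hyperbolic polytope, and it takes affine segments to geodesics. These identifications are equivariant and are compatible with passing to faces. From now on, cubes carry this metric.
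\end{construction}

\begin{prop}\label{prop:links}
For small $\eta$, the link $\Lk(v,Z_v)$ is $\CAT(1)$ for every vertex $v$ of $Z_0$.
\end{prop}
\begin{proof}
There are finitely many orbits, so we may fix $v$. The direction of the edge $h$ at $v$ is the component $u_h$ of $e_h$ orthogonal to $v$. Since $\langle e_h,v\rangle=O(\eta^2)$,
\[\langle u_h,u_k\rangle=\langle e_h,e_k\rangle-\frac{\langle e_h,v\rangle\langle e_k,v\rangle}{\langle v,v\rangle}=\langle e_h,e_k\rangle+O(\eta^4).\]
By \eqref{eq:gram}, the angle between adjacent edges $h$ and $k$ has cosine $-\eta\,a(h,k)+O(\eta^2)$. By Lemma~\ref{lem:full} and Proposition~\ref{prop:squares}, Theorem~\ref{thm:link} applies.
\end{proof}

Fix such an $\eta$.

\subsection{The cusps}

Use the norm $\|u\|^2=\frac12\sum_hu_h^2$, so that $\|\sigma(g)-\sigma(g')\|^2=\#(g,g')$. Let $\mathbb E$ be the affine Hilbert space obtained by completing the affine span of $Z$. Let $\Hy=\mathbb E\times(0,\infty)$ be the upper half-space model of real hyperbolic space, in which
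\[\cosh d_\Hy\bigl((x,y),(x',y')\bigr)=\frac{\|x-x'\|^2+y^2+y'^2}{2yy'}.\]
This is a complete $\CAT(-1)$ space, and $G$ acts on it through $\mathbb E$. Define
\[\iota\colon Q_B\to\Hy,\qquad\iota(x)=(x,y(x)),\qquad y(x)^2=\eta^{-2}+\frac12\sum_hx_hx_{h^*}.\]
On $Q_B$ the second sum in $\beta$ vanishes. Summing the identity
\[(s-t)^2+s(1-s)+t(1-t)=s(1-t)+t(1-s)\]
over the walls gives
\[\|x-x'\|^2+y(x)^2+y(x')^2=-2\eta^{-2}\langle x,x'\rangle\qquad(x,x'\in Q_B).\]
Hence $\iota$ is an isometry on each cube of $Q_B$, and it takes convex subsets of $Q_B$ to convex subsets of $\Hy$. If $x=\sum\mu_ww$ is a convex combination of vertices, then computing variances one wall at a time gives
\begin{equation}\label{eq:var}
y(x)^2=\eta^{-2}+\sum_w\mu_w\|w-x\|^2.
\end{equation}

\begin{construction}\label{con:Y}
Let $V_B$ be the set of all vertices of the cubes $F_B(v)$, as $v$ ranges over the vertices of $A_B$. The \emph{cusp} $K_B$ is the closure of $\iota(\operatorname{conv}V_B)$, taken in a separate copy of $\Hy$ for each $B$. Let $Y$ be obtained from $Z_0$ by attaching each $K_B$ along $\iota|_{A_B}$, and give $Y$ the resulting length metric. The group $G$ acts on $Y$ by isometries.
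\end{construction}

By Proposition~\ref{prop:structure}, the set $V_B$ contains $\sigma(B_0)$ and consists of finitely many orbits under the stabilizer of $B$. So it lies in a bounded neighborhood of $\sigma(B_0)$ in $\mathbb E$. Since the wall structure is undistorted, bounded subsets of $V_B$ are finite. Likewise, bounded subsets of $\mathbb E$ meet finitely many cubes of $A_B$, so $\iota$ embeds $A_B$ as a closed subset of $K_B$.

\begin{lemma}\label{lem:cusp}
The cusp $K_B$ is proper. It contains the vertical rays $\{\sigma(p)\}\times[\eta^{-1},\infty)$ for $p\in B_0$, and it lies in a bounded neighborhood of their union.
\end{lemma}
\begin{proof}
Fix $w_0\in V_B$, and let $x=\sum\mu_ww$ range over convex combinations for which $\iota(x)$ lies in a given bounded set. By \eqref{eq:var}, there is a constant $T$ with
\[\sum_w\mu_w\|w-w_0\|^2=\|x-w_0\|^2+y(x)^2-\eta^{-2}\le T.\]
Replace each $w$ with $\|w-w_0\|>n$ by $w_0$. This moves $x$ by at most $T/n$, into the convex hull of a fixed finite set. As $y(x)$ ranges over a bounded subset of $[\eta^{-1},\infty)$, bounded subsets of $K_B$ are totally bounded. Since $K_B$ is complete, it is proper.

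The set $\sigma(B_0)$ is unbounded, and as $p'\to\infty$ in $B_0$ the geodesics from $\iota\sigma(p)$ to $\iota\sigma(p')$ converge to the vertical ray over $\sigma(p)$. So this ray lies in $K_B$.

Finally, for $x\in\operatorname{conv}V_B$, equation \eqref{eq:var} gives $w\in V_B$ with $\|w-x\|\le y(x)$. Since $y(x)\ge1$, some $p\in B_0$ satisfies $\|\sigma(p)-x\|\le Cy(x)$, with $C$ uniform. Thus $\iota(x)$ is at bounded distance from $(\sigma(p),y(x))$.
\end{proof}

\subsection{Curvature and large-scale geometry}

\begin{prop}\label{prop:cat}
The space $Y$ is proper and $\CAT(-1)$.
\end{prop}
\begin{proof}
We first show that $Y$ is locally $\CAT(-1)$. This is clear at points of $K_B\setminus A_B$. Let $x\in Z_0$, and let $v$ be a vertex of the smallest cube containing $x$. The open star of $v$ in $Z_v$ is locally isometric to an open subset of the hyperbolic cone over $\Lk(v,Z_v)$. By Proposition~\ref{prop:links} and Berestovskii's theorem \cite[Theorem II.3.14]{BH}, a small closed ball $U$ about $x$ in $Z_v$ is $\CAT(-1)$.

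Only finitely many $A_B$ contain $x$. For each of them we have $x\in F_B(v)$ and $\iota(F_B(v))\subset K_B$. By Lemma~\ref{lem:full}, the corresponding ball about $x$ in $Y$ is obtained from $U$ by attaching, for each such $B$, a ball of $K_B$ along $U\cap F_B(v)$.

The set $U\cap F_B(v)$ is a ball in a convex polytope, so it is convex in $K_B$. It is also convex in $U$. To see this, consider a geodesic segment in the polytope. At each interior point of the segment, its two directions are antipodal directions of the open face containing that point, so they are at distance $\pi$ in the space of directions of $Z_v$. The segment is therefore a local geodesic of $U$, and hence a geodesic. Applying Reshetnyak's gluing theorem \cite[Theorem II.11.1]{BH} once for each $B$ shows that the ball in $Y$ is $\CAT(-1)$.

Next, $Z$ and $Y$ are obtained from $Z_0$ by attaching the contractible spaces $Q_B$ and $K_B$, respectively, along $A_B$. The inclusion $A_B\subset Q_B$ is a cofibration because $A_B$ is a subcomplex. The inclusion $A_B\subset K_B$ is a cofibration because it is a closed inclusion of metrizable ANRs. Here $K_B$ is an ANR because it is a convex subset of a Hilbert space in the Klein model. Thus $Z$ and $Y$ are both homotopy equivalent to $Z_0$ with each $A_B$ coned off. By Lemma~\ref{lem:sc}, $Y$ is connected and simply connected.

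Finally, $Y$ is locally compact by Proposition~\ref{prop:structure} and Lemma~\ref{lem:cusp}. By cocompactness, closed balls of some uniform radius about points of $Z_0$ are compact. A Cauchy sequence therefore lies eventually in one such ball or in a single cusp, so $Y$ is complete. The Hopf--Rinow theorem shows that $Y$ is proper and geodesic, and the Cartan--Hadamard theorem \cite[Theorem II.4.1]{BH} shows that it is $\CAT(-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The action on $Y$ is proper, since $Y$ is proper and $G$ acts properly on the closed subset $Z_0$. By Proposition~\ref{prop:cat}, it remains to find an equivariant quasi-isometry $\Phi\colon X^{(0)}\to Y$. Define
\[\Phi(g)=\sigma(g)\quad\text{for }g\in G,\qquad\Phi(p,n)=\bigl(\sigma(p),\,2^{n/2}\eta^{-1}\bigr)\in K_B\quad\text{for }(p,n)\in B.\]
This map is equivariant. It is coarsely surjective by Proposition~\ref{prop:structure}(2) and Lemma~\ref{lem:cusp}.

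Adjacent vertices have images at uniformly bounded distance. This is clear for edges of the Cayley graph and for vertical edges. For a horizontal edge at depth $n$, it follows from
\[\|\sigma(p)-\sigma(p')\|^2=\#(p,p')\le K'2^n.\]

Since $X$ and $Y$ are geodesic, it now suffices to show that a bound $d_Y(\Phi z,\Phi z')\le T$ implies a bound on $d(z,z')$.

Suppose first that the geodesic $[\Phi z,\Phi z']$ meets $Z_0$. The height $y$ is uniformly bounded on the sets $\iota(A_B)$, so the depths of $z$ and $z'$ are bounded in terms of $T$. Then $d_Y(\sigma(\pi z),\sigma(\pi z'))$ is bounded, and properness of the action bounds $d(z,z')$.

Otherwise the geodesic lies in a single cusp $K_B$, and $z=(p,n)$ and $z'=(p',n')$ both lie in $B$. The distance formula in $\Hy$ bounds $|n-n'|$ and $2^{-n}\#(p,p')$ in terms of $T$. Since the wall structure is undistorted, (F2) then bounds $2^{-n}d_P(p,p')$. So $d(z,z')$ is again bounded.
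\end{proof}

\subsection{Coxeter groups and cubulated groups}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Each reflection of $W$ divides $W$ into two halfspaces. The number of these walls separating two elements equals their distance in the standard word metric \cite[Chapter 4]{Dav}. So the reflections define an undistorted wall structure.

The stabilizer of a wall is the centralizer of its reflection. It acts properly and cocompactly on the fixed set of that reflection in the Davis--Moussong complex. The complex is $\CAT(0)$ \cite{Mou}, so this fixed set is convex. Hence wall stabilizers are finitely generated and undistorted. By (F3), they are relatively quasiconvex for every choice of $\cP$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
Let a subgroup $G_0$ of finite index $n$ act geometrically on a $\CAT(0)$ cube complex $C$. Hyperplanes are convex and their stabilizers act cocompactly on them, so these stabilizers are finitely generated and undistorted. The induced action of $G$ on $C^n$ has quasi-isometrically embedded orbits, and its hyperplane stabilizers are commensurable with conjugates of those of $G_0$. Now apply (F3) and Theorem~\ref{thm:main}.
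\end{proof}

\end{document}
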